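\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newcommand{\n}{\noindent}
\newcommand{\vs}{\vspace{5pt}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bH}{\mathbb{H}^3}
\newcommand{\SL}{\mathrm{SL}(2,\bC)}
\newcommand{\Ga}{\Gamma}
\newcommand{\ga}{\gamma}
\newcommand{\eps}{\epsilon}
\newcommand{\bs}{\backslash}
\newcommand{\cg}{\mathcal{G}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\newcommand{\bproof}{\n{\it Proof: }}
\newcommand{\eproof}{\quad QED\vs}

\begin{document}

\title{Instability of Complex Structures on Quotients of $\SL$}
\author{Claude}
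\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\Ga$ be a co-compact lattice in $\SL$. Ghys showed that the small
deformations of $\Ga\bs\SL$ are quotients of $\SL$ by left and right
translations. We prove that this fails for deformations in the large. After
passing to a subgroup of finite index, the deformation class contains
infinitely many threefolds without any holomorphic affine connection. They
arise from zeros of twisted Alexander polynomials, which we locate by counting
closed geodesics. We also prove that Ghys's manifolds are closed under
deformation limits, so that no single family over a connected manifold joins
$\Ga\bs\SL$ to the new examples.
\end{abstract}

\n{AMS Subject Classification: 32G05; 32J17, 22E40, 57K32}

\section{Introduction}

Let $X=\Ga\bs G$ be a compact quotient of a Lie group, with an invariant
complex structure. A basic problem is to decide whether the deformations of
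$X$ can still be described in terms of $G$. Console, Fino and Poon \cite{CFP}
proved that small deformations of abelian complex structures on nilmanifolds
are invariant. By \cite{Ro1} and \cite{HST}, this is now known for all
invariant complex structures on nilmanifolds. Deformations in the large, that
is, manifolds joined to $X$ by a chain of smooth families, were determined for
tori in \cite{Ca} and for several classes of nilmanifolds in \cite{Ro2}.

For a complex simple group, $X$ is locally rigid unless $G$ is locally
isomorphic to $\SL$ \cite{Ra}. From now on $G=\SL$. Ghys \cite{Gh} proved that
every small deformation of $\Ga\bs G$ is the quotient of $G$ by an action
\begin{equation}\label{ghys}
x\longmapsto \ga\, x\,\rho(\ga)^{-1},\qquad \rho\in\mathrm{Hom}(\Ga,G).
\end{equation}
We call such a quotient a {\it Ghys manifold} whenever $\Ga$ is a torsion-free
co-compact lattice and the action is free and properly discontinuous. Ghys
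manifolds carry holomorphic Riemannian metrics, hence holomorphic affine
connections. It is natural to expect that they fill up the deformation class
of $\Ga\bs G$, and it is asserted in \cite{Ja} that they form an open part of
the Teichm\"uller stack. Our main result shows that neither is true.

\vs\n{\bf Theorem A}\quad{\it Every co-compact lattice in $G$ has a
torsion-free subgroup $\Ga$ of finite index with the following property. There
are infinitely many pairwise non-biholomorphic deformations in the large of
$\Ga\bs G$ that admit no holomorphic affine connection. Each of them is an
arbitrarily small deformation of a Ghys manifold, has trivial canonical
bundle, and is a quotient of $G$ by polynomial automorphisms.}\vs

For the proof, we first produce a finite cover of the hyperbolic manifold
$\Ga\bs\bH$ on which an integral cohomology class is calibrated by a single
closed geodesic (Section~\ref{manifolds}). The class gives an annulus of Ghys
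manifolds. The cohomology of their tangent sheaves contains twisted cohomology
groups of $\Ga$, one for each symmetric power of $\bC^2$. The central point is
that infinitely many of these groups jump {\it inside} the annulus
(Theorem~\ref{zeros} in Section~\ref{cohom}). The resulting classes are
unobstructed, much like the resonant deformations of a Hopf surface
(Section~\ref{deformation}).

\

The examples are reached in two steps, and one step is not enough
(Section~\ref{limits}).

\vs\n{\bf Theorem B}\quad{\it In a smooth family of compact complex manifolds
over a disc, either every fibre is a Ghys manifold, or the parameters of the
Ghys fibres form a closed discrete set. If a smooth family over a connected
complex manifold has one fibre $\Ga\bs G$, with $\Ga$ torsion-free, then all
its fibres are Ghys manifolds.}\vs

The closest earlier result is Tholozan's \cite{Th}, which concerns limits that
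are already known to be modelled on $G$. The issue in Theorem B is to show that
the model does not degenerate. We do not classify the whole deformation class,
and we do not know whether Theorem A holds without passing to a subgroup when
$b_1(\Ga)>0$.

\section{Ghys manifolds}\label{manifolds}

Let $\Ga\subset G$ be a torsion-free co-compact lattice and $M=\Ga\bs\bH$. We
identify non-trivial conjugacy classes of $\Ga$ with oriented closed
geodesics. We write $L(\ga)\in\bC/2\pi i\bZ$ for the complex length,
$\ell(\ga)=\re L(\ga)$, and $\mu(\ga)$ for the multiplicity of $\ga$ over the
underlying primitive geodesic.

\begin{definition}\label{cal}
A closed geodesic $\ga_0$ of length $\ell_0$ is {\rm calibrated} by a
homomorphism $\phi:\Ga\to\bZ$ if $\phi(\ga_0)=1$, the tube of radius $2$ about
$\ga_0$ is embedded in $M$, and there is a $1$-Lipschitz function
$f:\bH\to\bR$ such that
\[
f(\ga p)=f(p)+\ell_0\,\phi(\ga)
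\]
and $f$ is locally $\frac23$-Lipschitz outside the preimage of the tube $U$ of
radius $1$.
\end{definition}

\begin{lemma}\label{cover}
Every co-compact lattice in $G$ has a torsion-free subgroup of finite index
with a calibrated geodesic.
\end{lemma}

\bproof We may assume that the lattice $\Ga_1$ is torsion-free. By Kahn and
Markovic \cite{KM} it contains a closed quasi-Fuchsian surface group $Q$. We
may assume that $Q$ preserves both sides of the convex hull $K$ of its limit
set. Choose $g\in\Ga_1$ whose fixed points lie in different components of the
domain of discontinuity $\Omega_Q$. Let $a:\bH\to\bR$ be the orthogonal
projection to the axis of $g$, parametrized by arc length, and let $o$ be the
point of the axis with $a(o)=0$. Then $|da|=1/\cosh r$ at distance $r$ from
the axis.

Let $\ga_0$ be a high power of $g$, of length $\ell_0$. The half-spaces
$P_\pm=\{\pm a\ge\ell_0/2\}$ then lie on opposite sides of $K$, and their
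closures in the closed ball miss the closure of $K$. Put
\[
b=\pm\frac{\ell_0}2\min\Bigl(1,\frac{\dist(\cdot,K)}{2\ell_0}\Bigr),
\]
with the sign $\pm$ on the side of $P_\pm$. This function is $Q$-invariant and
$\frac14$-Lipschitz. Choose a ball $B_1$ centred at $o$ which contains the
compact set of points of $P_+\cup P_-$ within $2\ell_0$ of $K$, and also the
compact set $\{|a|\le\ell_0/2,\ r\le3\}$. Let $\kappa$ be a
$1/(4\ell_0)$-Lipschitz cut-off which is $0$ on $B_1$ and $1$ outside a larger
ball $B_2$. On the slab $|a|\le\ell_0/2$ set $u=(1-\kappa)a+\kappa b$. Then
$u=a$ on $B_1$, we have $|du|\le\frac12$ outside $B_1$, and $u=\pm\ell_0/2$ on
$\partial P_\pm$.

The closure of $P_+\cup P_-\cup B_2$ is compact in $\bH\cup\Omega_Q$. By
residual finiteness, its translates under some finite index subgroup
$Q'\subset Q$ are pairwise disjoint. Let $E$ be the complement of the
$Q'$-translates of the interiors of $P_\pm$. Extend $u$ from $B_2\cap E$ to a
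$Q'$-invariant function on $E$, equal to $b$ outside $Q'B_2$. Put
$H=\langle Q',\ga_0\rangle$. By Klein's combination theorem, $H\bs\bH$ is
obtained from $Q'\bs E$ by gluing $\partial P_-$ to $\partial P_+$ with
$\ga_0$. So $u$ induces a map $H\bs\bH\to\bR/\ell_0\bZ$ which is constant,
equal to $\ell_0/2$, outside a compact set. It has degree one on $\ga_0$ and
satisfies the bounds of Definition~\ref{cal}.

By Agol \cite{Ag}, $H$ is separable in $\Ga_1$. By Scott's criterion
\cite{Sc}, any compact subset of $H\bs\bH$ therefore embeds in a finite cover
of $\Ga_1\bs\bH$. Take a large one, extend the map by a constant, and lift it
to $\bH$. \eproof

Until the end of Section~\ref{deformation} we fix $\Ga$, $\ga_0$, $\phi$ and
$f$ as in Definition~\ref{cal}. Put
\[
\mathbb A=\{s\in\bC^*:\ 2\,\bigl|\log|s|\bigr|<\ell_0\},\qquad
\rho_s(\ga)=\diag(s^{\phi(\ga)},s^{-\phi(\ga)}).
\]
The next lemma is the contraction argument of Salein \cite{Sa} and
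Gu\'eritaud--Kassel \cite{GK}.

\begin{lemma}\label{annulus}
For $s\in\mathbb A$ the representation $\rho_s$ defines a Ghys manifold $X_s$.
These form a smooth family over $\mathbb A$, and $X_1=\Ga\bs G$.
\end{lemma}

\bproof Let $F_s(p)$ be the point with parameter $(2\log|s|/\ell_0)f(p)$ on
the axis of the diagonal group. Then $F_s:\bH\to\bH$ is a contraction, and
$F_s(\ga p)=\rho_s(\ga)F_s(p)$. Send $(x,s)\in G\times\mathbb A$ to $(p,s)$,
where $p$ is the fixed point of $x\circ F_s$. This map is continuous and
proper, and it intertwines (\ref{ghys}) with the action of $\Ga$ on $\bH$.
\eproof

\section{Cohomology theory}\label{cohom}

Let $V_m$ be the space of homogeneous polynomials of degree $m$ on $\bC^2$.
For $t\in\bC^*$, let $V_m(t)$ be the $\Ga$-module $V_m$ with the action
$\ga\cdot c=t^{\phi(\ga)}\,c\circ\ga^{-1}$. The aim of this section is the
following result.

\begin{theorem}\label{zeros}
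For infinitely many even $m$ there is $t\in\bC^*$ with
\[
H^1(\Ga,V_m(t))\ne0,\qquad 0<\bigl|\log|t|\bigr|<\Bigl(\frac m2+1\Bigr)\ell_0 .
\]
\end{theorem}

The geodesic $\ga_0$ alone would produce a jump exactly on the boundary of
this range. We shall see that the geodesics which follow $\ga_0$ except for
one excursion push it inside, for suitable $m$. The letter $C$ denotes
positive constants depending only on the data of Definition~\ref{cal}.

\subsection{Closed geodesics}

For $n\ge1$, let $\mathcal S_n$ be the set of conjugacy classes $\ga$ with
$\phi(\ga)=n$, other than that of $\ga_0^n$. The {\it defect} of
$\ga\in\mathcal S_n$ is $D(\ga)=\ell(\ga)-n\ell_0$.

\begin{lemma}\label{count}
There is $d_0>0$ such that $D\ge d_0$ on every $\mathcal S_n$. Each
$\ga\in\mathcal S_n$ is represented by a word
$g_1\ga_0^{j_1}\cdots g_r\ga_0^{j_r}$ with
\[
r+\sum|g_i|\le CD(\ga),\qquad j_i\ge-CD(\ga),\qquad \sum|j_i|\le n+CD(\ga),
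\]
where $|\cdot|$ is a word length on $\Ga$. Moreover, if $0<\eps\le1$,
$d'\ge d_0$ and $e^k\ge2(2/\eps)^C$, then
\begin{equation}\label{tail}
\sum_{\ga\in\mathcal S_n,\ D(\ga)\ge d'}e^{-kD(\ga)}
\le 2\,e^{\eps n}(2/\eps)^{C(d'+1)}e^{-kd'} .
\end{equation}
\end{lemma}

\bproof The defect is the integral of $1-df(\dot\ga)\ge0$ along $\ga$. Hence
it is at least one third of the time spent outside $U$. The geodesic is not
contained in $U$. If it misses $U$, this time is at least the systole of $M$.
Otherwise, by convexity of the distance to $\ga_0$, each excursion from $U$
reaches radius $2$ and so has length at least $2$. This gives $d_0$, and it
bounds the number and the total length of the excursions by $CD$.

Join the ends of the excursions to a base point on $\ga_0$ by short arcs in
$U$. The excursions become the $g_i$, and the visits to $U$ become the
$\ga_0^{j_i}$. Such a visit has length at least $|j_i|\ell_0-C$, and $f$
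changes along it by $j_i\ell_0+O(1)$. The bounds on the exponents follow.

For $D\le d'$ there are at most $e^{Cd'}$ choices of $(r,g_1,\dots,g_r)$.
With $N$ an integer close to $n+Cd'$, the exponents can be chosen in at most
\[
2^r\binom{N+r}{r}\le2^r(1+\eps)^{N+r}\eps^{-r}
\]
ways. So at most $e^{\eps n}(2/\eps)^{Cd'}$ classes have $D\le d'$. Summing
over unit intervals of defects gives (\ref{tail}). \eproof

Put $L_0=L(\ga_0)$.

\begin{lemma}\label{low}
There are numbers $0<d<d_1$ and a non-empty finite set
$\mathcal D\subset\bC/2\pi i\bZ$ of elements of real part $d$, with the
following property. For large $n$, the set
$\mathcal S_n'=\{\ga\in\mathcal S_n: D(\ga)\le d_1\}$ is non-empty and of
bounded cardinality, and each of its elements satisfies
\[
L(\ga)=nL_0+\delta+O(e^{-n\ell_0})\qquad\text{for some }\delta\in\mathcal D .
\]
\end{lemma}

\bproof Conjugate so that $\ga_0=\diag(\lambda,\lambda^{-1})$ with
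$|\lambda|>1$. The stabilizer of its axis in $\Ga$ is $\langle\ga_0\rangle$,
and two axes with a common endpoint coincide. So no entry of a matrix
$g\in\Ga\setminus\langle\ga_0\rangle$ vanishes. Put
$\delta(g)=\log g_{11}^2-\phi(g)L_0$. Let
$w=g_1\ga_0^{j_1}\cdots g_r\ga_0^{j_r}$, where the
$g_i\notin\langle\ga_0\rangle$ are fixed and all $j_i\to+\infty$. Computing
the trace gives
\begin{equation}\label{trace}
L(w)=\phi(w)L_0+\sum_i\delta(g_i)+O(e^{-\ell_0\min j_i}).
\end{equation}
If $g\ga_0^j$ had the same trace as $\ga_0^{j+\phi(g)}$ for infinitely many
$j$, we would get $g_{11}g_{22}=1$, that is $g_{12}g_{21}=0$. Hence
$g\ga_0^j\in\mathcal S_{j+\phi(g)}$ for large $j$, and
$d:=\inf_g\re\delta(g)\ge d_0$.

Consider a sequence of classes in $\mathcal S_n$ with $n\to\infty$ and
$D\le3d/2$. By Lemma~\ref{count}, along a subsequence they are given by words
with fixed $r$ and $g_i$, in which each exponent is constant or tends to
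$+\infty$. Absorb the constant exponents, and then any letter lying in
$\langle\ga_0\rangle$. We reach words as in (\ref{trace}), with $r\ge1$. The
bound on $D$ forces $r=1$.

It follows that there is a finite set
$\cg\subset\Ga\setminus\langle\ga_0\rangle$ such that, for large $n$, every
class in $\mathcal S_n$ with $D\le3d/2$ contains some $g\ga_0^{n-\phi(g)}$
with $g\in\cg$. In particular the infimum $d$ is attained on $\cg$. Choose
$d_1\in(d,3d/2)$ below all other values of $\re\delta$ on $\cg$, and let
$\mathcal D$ consist of the values $\delta(g)$, $g\in\cg$, of real part $d$.
\eproof

\subsection{Twisted Alexander polynomials}

For $m\ge1$, let $\Delta_m(t)$ be the twisted Alexander polynomial of
$(M,\phi,V_m)$, that is, the order of $H_1(M,V_m\otimes\bC[t^{\pm1}])$. Since
$V_m(t)$ has no invariants, $\Delta_m$ represents the Reidemeister torsion,
and it vanishes at $t$ exactly when $H^1(\Ga,V_m(t))\ne0$. By Poincar\'e
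duality its zeros are symmetric under $t\mapsto1/t$. By Raghunathan's
vanishing theorem, in the twisted form of \cite{BDHP}, it has no zero on the
unit circle. It has at most $Cm$ zeros, because it divides a non-zero minor of
a Fox matrix of size at most $Cm$ whose entries have bounded degree.

We use M\"uller's formula \cite{Mu}, extended to unitary characters in
\cite{BDHP}. For every integer $k\ge3$ there is a constant $c_k>0$ such that
\begin{equation}\label{muller}
\left|\frac{\Delta_{2k-2}(t)}{\Delta_{2k}(t)}\right|
=c_k\prod_{\ga\ \mathrm{primitive}}\bigl|1-t^{\phi(\ga)}e^{-kL(\ga)}\bigr|,
\qquad |t|=1 .
\end{equation}
The product runs over oriented geodesics and converges absolutely.

\vs\n{\it Proof of Theorem \ref{zeros}: } Suppose that for all large even $m$
there is no zero of $\Delta_m$ with $|\log|t||<(m/2+1)\ell_0$. Let $k$ be
large. Let $y_i$ run over the numbers $e^{k\ell_0}/t$ and their complex
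conjugates, where $t$ is a zero of $\Delta_{2k-2}$ with $|t|>1$. Define $z_i$
in the same way from $\Delta_{2k}$. There are at most $Ck$ of each, and
\[
|y_i|\le1,\qquad |z_i|\le e^{-\ell_0}.
\]
Take logarithms in (\ref{muller}) and compare the coefficients of $t^n$, using
$L(\ga^{-1})=L(\ga)$. For $n\ge1$ we get
\begin{equation}\label{power}
P_n:=\sum_i y_i^n-\sum_i z_i^n=2\re\bigl(\omega^n(1+E_n)\bigr),
\end{equation}
where
\[
\omega=e^{-ik\im L_0},\qquad
E_n=n\sum_{\ga\in\mathcal S_n}\frac{e^{-k(L(\ga)-nL_0)}}{\mu(\ga)} .
\]

\n{\em 1st step: only two of the $y_i$ are close to the unit circle.} Consider
\[
F(x)=\frac{\prod(1-y_ix)}{\prod(1-z_ix)}=\exp\Bigl(-\sum_{n\ge1}P_n\frac{x^n}n\Bigr),
\qquad h(x)=F(x)-(1-\omega x)(1-\bar\omega x).
\]
Fix a small $\eta>0$. By (\ref{power}) and (\ref{tail}) with $\eps=\eta/2$,
we have $|h|\le C_\eta e^{-kd_0}$ on $|x|=1-\eta$ for large $k$.

The rational function $h$ has at most $Ck$ poles on the sphere, all in
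$|x|\ge e^{\ell_0}$. Multiply it by the Blaschke product of the exterior of
the circle $|x|=1-\eta$ that cancels these poles. On $|x|=1+\eta$ each factor
has modulus at least $1-C\eta$. The maximum principle now gives the
Bernstein--Walsh type estimate
\[
|h|\le C_\eta\,e^{-kd_0+C\eta k}\qquad\text{on }|x|=1+\eta .
\]
We fix $\eta$ so small that this tends to zero as $k\to\infty$, and that
$1+\eta<e^{\ell_0}$. By Rouch\'e's theorem $F$ has exactly two zeros in
$|x|\le1+\eta$, say $1/y_1$ and $1/y_2$. Hence
$P_n=y_1^n+y_2^n+O(k(1+\eta)^{-n})$, and
\begin{equation}\label{upper}
\tfrac12(P_n^2-P_{2n})=(y_1y_2)^n+O\bigl(k^2(1+\eta)^{-n}\bigr)
\le1+O\bigl(k^2(1+\eta)^{-n}\bigr),
\end{equation}
uniformly in $n$.

\vs\n{\em 2nd step: a choice of $n$ and $k$ violating (\ref{upper}).} From
(\ref{power}),
\begin{equation}\label{lower}
\begin{split}
\tfrac12(P_n^2-P_{2n})&=|1+E_n|^2+\re\bigl(\omega^{2n}(2E_n+E_n^2-E_{2n})\bigr)\\
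&\ge1+2\re E_n-|2E_n-E_{2n}| .
\end{split}
\end{equation}
Put $N_n=\sum_{\ga\in\mathcal S_n'}1/\mu(\ga)$. The multiplicities in this sum
are at most $d_1/d_0$. So for large $n$ the number $N_n$ ranges over a finite
set of positive values. Therefore $N_{2n}\le N_n$ for infinitely many $n$, and
we let $n\to\infty$ through these.

Apply Dirichlet's theorem to the multiples of $\lceil\sqrt n\,\rceil$. It
gives integers $k=k(n)$ with
\[
\sqrt n\le k\le2n^{3/4},\qquad e^{ik\im\delta}\to1\quad\text{for all }\delta\in\mathcal D .
\]
Use Lemma~\ref{low} for the classes of defect at most $d_1$, and (\ref{tail})
with $\eps=1/n$ for the others. The latter contribute $O(n^Ce^{-kd_1})$, which
is $o(e^{-kd})$. Thus
\[
E_n=ne^{-kd}(N_n+o(1)),\qquad E_{2n}=2ne^{-kd}(N_{2n}+o(1)).
\]
As $N_{2n}\le N_n$, the right-hand side of (\ref{lower}) equals
$1+2ne^{-kd}(N_{2n}+o(1))$. Since $k=o(n)$, this contradicts (\ref{upper}).
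\eproof

\section{Deformation theory}\label{deformation}

Take $m\ge12$ and $t$ as in Theorem~\ref{zeros}, and choose $s$ with
$s^{m+2}=t$. The inequality in that theorem says precisely that
$s\in\mathbb A$ and $|s|\neq1$. Put $\chi=s^\phi$. Write an element of $G$ as
a pair of columns $(u,v)$. The action defining $X_s$ is
\[
A_\ga(u,v)=\bigl(\chi(\ga)^{-1}\ga u,\ \chi(\ga)\ga v\bigr).
\]
For $c\in V_m$ and $\lambda\in\bC^*$ define automorphisms of $G$ by
\[
S_c(u,v)=(u,\ v+c(u)u),\qquad T_\lambda(u,v)=(\lambda u,\lambda^{-1}v).
\]
They preserve the bi-invariant holomorphic volume form $\Omega$, and
\begin{equation}\label{relations}
S_cS_{c'}=S_{c+c'},\qquad A_\ga S_cA_\ga^{-1}=S_{\ga\cdot c},\qquad
T_\lambda S_cT_\lambda^{-1}=S_{\lambda^{-m-2}c},
\end{equation}
where $\ga\cdot c$ is the action of $V_m(t)$. Fix a cocycle $(c_\ga)$ with
non-zero class in $H^1(\Ga,V_m(t))$. By (\ref{relations}), for every
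$\eps\in\bC$ the rule
\begin{equation}\label{action}
\ga\longmapsto S_{\eps c_\ga}A_\ga
\end{equation}
is an action of $\Ga$ on $G$ by polynomial automorphisms.

\begin{proposition}\label{family}
The actions (\ref{action}) are free, properly discontinuous and co-compact.
Their quotients $Y_\eps$ form a smooth family over $\bC$ with $Y_0=X_s$. All
$Y_\eps$ with $\eps\ne0$ are biholomorphic.
\end{proposition}

\bproof A partition of unity on $X_s$ gives a smooth map $B:G\to V_m$ with
$B(A_\ga x)=\ga\cdot B(x)+c_\ga$. The map $\Psi_\eps(x)=S_{\eps B(x)}(x)$
intertwines $A_\ga$ with $S_{\eps c_\ga}A_\ga$. It preserves each line
$x(z)=(u,v+zu)$, on which it reads
\[
z\longmapsto z+\eps\,\beta(z),\qquad \beta(z)=B(x(z))(u).
\]
Under $A_\ga$ both $z$ and $\beta$ are multiplied by $\chi(\ga)^2$, up to
additive constants. So the norm of $d\beta$ is a continuous function on the
compact manifold $X_s$. For small $\eps$, the map $\Psi_\eps$ is therefore a
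diffeomorphism of each line, hence of $G$. This proves the claims near
$\eps=0$. Finally, $T_\lambda$ commutes with $A_\ga$ and conjugates the action
with parameter $\eps$ to the one with parameter $\lambda^{-m-2}\eps$. \eproof

We shall use two consequences of Weyl's unitary trick. First, a holomorphic
function on $G$ which is left invariant under a Zariski dense subgroup, such
as $[\Ga,\Ga]$, is constant. Second, let $G\times\bC^*$ act on $G$ by left
translations and the $T_\lambda$. Then a finite-dimensional invariant subspace
$W$ of a space $\mathcal T$ of holomorphic tensor fields has an invariant
complement. As $A_\ga\in G\times\bC^*$, the map
$H^1(\Ga,W)\to H^1(\Ga,\mathcal T)$ is injective.

\begin{proposition}\label{noconn}
The manifold $Y_1$ has no holomorphic affine connection.
\end{proposition}

\bproof Consider pairs $(e,\nabla)$, where $e$ is a function and $\nabla$ is
an operator on vector fields with
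$\nabla(gZ)=e\,dg\otimes Z+g\nabla Z$. Such pairs along the fibres are the
sections of a holomorphic vector bundle $\mathcal C$ on the total space of the
family. The group $\bC^*$ acts on $\mathcal C$ through the $T_\lambda$.

We first show that every holomorphic section over $Y_0$ is invariant under
$G\times\bC^*$ when lifted to $G$. The function $e$ is constant. Let
$\nabla^L$ be the bi-invariant connection for which left invariant fields are
parallel. Then $\nabla-e\nabla^L$ is a $\Ga$-invariant tensor. Its
coefficients in a left invariant frame are $[\Ga,\Ga]$-invariant, hence
constant. It is then invariant under $\rho_s(\Ga)$, which is Zariski dense in
the diagonal group because $|s|\ne1$.

Suppose now that $Y_1$ has a holomorphic connection. Then so does every
$Y_\eps$ with $\eps\ne0$. By Grauert's theorem there is a section
$(e,\nabla_\eps)$ of $\mathcal C$ over a disc about $\eps=0$ with
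$e\not\equiv0$. Here $e$ depends only on $\eps$. Taking a Fourier component
for the action of $S^1\subset\bC^*$, we may assume that the section is an
eigenvector and that $e$ is a power of $\eps$. Dividing by a power of $\eps$,
we may also assume that it does not vanish identically on $Y_0$. Its
restriction to $Y_0$ is invariant, so the eigenvalue is trivial and $e=1$.

We have thus obtained a holomorphic family $\nabla_\eps$ of connections on
$G$, invariant under (\ref{action}), with $\nabla_0$ invariant under
$G\times\bC^*$. Let $Z_c$ be the vector field generating the flow $S_{\eps c}$.
Differentiating the invariance at $\eps=0$ shows that
$\ga\mapsto\mathcal L_{Z_{c_\ga}}\nabla_0$ is a coboundary in the space of
holomorphic tensors. The map $c\mapsto\mathcal L_{Z_c}\nabla_0$ is
$G\times\bC^*$-equivariant. It is injective, since $V_m$ is irreducible of
dimension greater than $12$, while the vector fields preserving a connection
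on a threefold form a space of dimension at most $12$. Hence $(c_\ga)$ is a
coboundary in $V_m(t)$, contrary to its choice. \eproof

\n{\it Proof of Theorem A: } Choose $\Ga$ by Lemma~\ref{cover}. By
Lemma~\ref{annulus} and Proposition~\ref{family}, each $Y_1$ is a deformation
in the large of $\Ga\bs G$ and an arbitrarily small deformation of $X_s$. The
form $\Omega$ trivializes its canonical bundle, and it has no connection by
Proposition~\ref{noconn}. It remains to see that there are infinitely many
such manifolds.

Since $G$ is Stein, $H^1(X_s,\Theta)=H^1(\Ga,\Theta(G))$. The fields $Z_c$
therefore embed the groups $H^1(\Ga,V_m(s^{m+2}))$, for all $m$, as
independent subspaces of this finite-dimensional space. So a given $s$ occurs
for only finitely many $m$, and Theorem~\ref{zeros} provides infinitely many
values of $s$.

Finally, $Y_1$ determines $s^2$ up to inversion. Call a character $\psi$ of
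$\Ga$ {\it special} if there is a non-zero holomorphic $1$-form $\theta$ on
the universal cover of $Y_1$ with $\ga^*\theta=\psi(\ga)\theta$. The form
$\det(u,du)$ shows that $\chi^{-2}$ is special. If $\psi$ is special, then by
semicontinuity such a form also exists for $Y_0$. That form is
$[\Ga,\Ga]$-invariant, hence left invariant, so $\psi\in\{1,\chi^2,\chi^{-2}\}$.
Thus every non-trivial special character has image $\langle s^2\rangle$.
\eproof

\begin{rem}
Theorem A contradicts Theorems 1 and 2 of the arXiv version of \cite{Ja}. The
computation of $H^1(X,\Theta)$ given there restricts to $\Ga_0=\ker\rho$ and
treats the action of $\Ga/\Ga_0$ on a cohomology group of $\Ga_0$ as trivial.
For $\rho=\rho_s$, this action has the zeros of the $\Delta_m$ among its
eigenvalues. Ghys's theorem, which concerns $\rho$ near the trivial
representation, is not affected.
\end{rem}

\section{Limits of Ghys manifolds}\label{limits}

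In this section $\Ga$ is any torsion-free co-compact lattice in $G$. We use
two known results.
\begin{description}
\item[(a)] If (\ref{ghys}) is properly discontinuous, then the translation
length of $\rho(\ga)$ is at most $\ell(\ga)$ for all $\ga$. This follows from
\cite[Theorem 1.3]{Ka} and Mostow rigidity.
\item[(b)] Among the $(G\times G,G)$-structures on a closed manifold, the
complete ones form an open and closed set \cite[Th\'eor\`eme 3]{Th}. Here
complete means that the developing map is a diffeomorphism onto $G$.
\end{description}

\begin{lemma}\label{algdim}
Let $X$ be a compact complex threefold with $\pi_1(X)=\Ga$ and a non-zero
holomorphic $3$-form. Then every meromorphic function on $X$ is constant.
\end{lemma}

\bproof Otherwise let $\pi:\hat X\to Z$ be a holomorphic model of the
algebraic reduction, with $Z$ smooth and projective. A very general fibre has
Kodaira dimension at most zero \cite[\S12]{Ue}, and it has a non-zero
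holomorphic form of top degree by adjunction. So it is a point, an elliptic
curve, or a surface of Kodaira dimension zero. Its fundamental group is thus
virtually nilpotent. The image of this group in $\Ga$ is normal, hence
trivial.

We obtain a surjection $\pi_1(Z_0)\to\Ga$, where $Z_0$ is a Zariski open set
over which $\pi$ is smooth. Each loop around a divisor of $Z\setminus Z_0$ has
a power that lifts to a contractible loop in $\hat X$. As $\Ga$ is
torsion-free, the surjection factors through $\pi_1(Z)$. It is then inverse to
the surjection $\Ga\to\pi_1(Z)$ induced by $\pi$. But $\Ga$ is not a K\"ahler
group \cite{CT}. \eproof

\begin{lemma}\label{schwarz}
Let $X$ be as in Lemma~\ref{algdim}. Let $y$ be a non-constant meromorphic
function on $\tilde X$ with $y\circ\ga=\ga(y)$ for all $\ga\in\Ga$.
\begin{description}
\item[(i)] If $q$ is meromorphic, $dq\wedge dy=0$ and $q\,dy^2$ is
$\Ga$-invariant, then $q=0$.
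\item[(ii)] If $z$ is a non-constant meromorphic function, equivariant for
$\rho:\Ga\to G$, and $dz\wedge dy=0$, then $\rho$ is conjugate to the
inclusion up to sign.
\end{description}
\end{lemma}

\bproof Suppose $q\ne0$. Put $p=q^{-1/2}$ locally, and let primes denote
$d/dy$. The function
\[
p'^2-2pp''=\frac{4qq''-5q'^2}{4q^3}
\]
is meromorphic and $\Ga$-invariant, so it is constant by Lemma~\ref{algdim}.
Differentiating gives $p'''=0$. Hence $p\,\partial_y$ is an element of
$\mathfrak{sl}(2,\bC)$ fixed by $\Ga$ up to sign, which is impossible. For
(ii), apply (i) to the Schwarzian derivative of $z$ with respect to $y$. It
shows that $z$ is a M\"obius function of $y$. \eproof

\begin{proposition}\label{limit}
Let $(X_\tau)$ be a smooth family over a disc. Suppose that $X_{\tau_k}$ is a
Ghys manifold for a sequence $\tau_k\to0$. Then $X_0$ is a Ghys manifold.
Moreover, along a subsequence, suitably chosen developing maps and holonomies
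of the $X_{\tau_k}$ converge to those of $X_0$.
\end{proposition}

\bproof Identify the universal covers smoothly with one manifold $\tilde X$.
We pass to subsequences without comment. By Mostow rigidity we may assume that
the developing maps $f_k:\tilde X\to G$ satisfy
$f_k(\ga x)=\ga f_k(x)\rho_k(\ga)^{-1}$ for a fixed lattice $\Ga$. By (a) the
characters of the $\rho_k$ are bounded. After conjugation, the $\rho_k$
themselves are bounded.

\vs\n{\em 1st step: volume forms.} The forms $\Omega_k=f_k^*\Omega$ have a
fixed non-zero period, up to sign, on $\tilde X\simeq S^3$. After division by
their norms they converge to a holomorphic form $\Omega_0\ne0$ on $X_0$. It
has no zeros by Hurwitz's theorem. If the norms were unbounded, the period of
$\Omega_0$ would vanish. Its class would then come from $H^3(\Ga,\bC)$, and
$H^6(\Ga,\bC)=0$ would give $\int\Omega_0\wedge\bar\Omega_0=0$. So the
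$\Omega_k$ themselves converge to a nowhere vanishing form.

\vs\n{\em 2nd step: normalization.} Let $K\subset\tilde X$ be a compact domain
containing a fundamental domain $K_0$ and its translates by a set of
generators. We use $L^2$ norms on $K$. After right multiplication by
$\mathrm{SU}(2)$, the columns $u_k,v_k$ of $f_k$ are orthogonal and
$\|u_k\|\ge\|v_k\|$. By equivariance and Montel's theorem, $f_k/\|u_k\|$
converges locally uniformly. The first column of the limit is non-zero, so the
norm of $u_k$ on $K_0$ is comparable with $\|u_k\|$. Writing
$(r_{ij})=\rho_k(\ga)^{-1}$ for a generator $\ga$, we have
\[
\ga^{-1}v_k(\ga x)=r_{12}\,u_k(x)+r_{22}\,v_k(x).
\]
Integration over $K_0$ gives $r_{12}=O(\|v_k\|/\|u_k\|)$. We may therefore
multiply $f_k$ on the right by a diagonal matrix so that both columns have the
same norm $R_k$, while $\rho_k$ stays bounded. Then $\rho_k\to\rho$, and
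$f_k/R_k$ converges to an equivariant holomorphic matrix $f$ on $\tilde X_0$.
The columns of $f$ are linearly independent over $\bC$.

Since $\det f_k=1$, the $R_k$ are bounded below. If they are bounded above,
then $f_k$ converges to a map into $G$, which is a local biholomorphism by the
first step. It is the developing map of a limit of complete structures, and
(b) finishes the proof.

\vs\n{\em 3rd step: $R_k\to\infty$ is impossible.} In this case $\det f=0$, so
\[
f=\sigma\begin{pmatrix}yz&y\\ z&1\end{pmatrix}
\]
with $y,z$ meromorphic. The function $y$ is equivariant for $\Ga$, hence
non-constant. The function $z$ is equivariant for the contragredient of
$\rho$, which is conjugate to $\rho$. It is non-constant because the columns
of $f$ are independent. Under $\ga$, the function $\sigma$ is multiplied by
$(cy+d)(c'z+d')$, where the two factors are the denominators of the M\"obius
maps acting on $y$ and $z$.

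Up to a constant, $\Omega=dx_{12}\wedge dx_{21}\wedge dx_{22}/x_{22}$. On
$f_k/R_k$ this expression gives $R_k^{-2}\Omega_k$, which tends to zero.
Therefore $dy\wedge dz\wedge d\sigma=0$.

We claim that $\rho$ is conjugate to the inclusion up to sign. If
$dy\wedge dz=0$, this is Lemma~\ref{schwarz}(ii). Otherwise $\sigma$ is
locally a function of $y$ and $z$. The meromorphic function
$\sigma^{-2}\partial_y\partial_z\log\sigma$ is invariant, hence constant. It
follows that
\[
q=\sigma\,\partial_y^2(1/\sigma)=(\partial_y\log\sigma)^2-\partial_y^2\log\sigma
\]
satisfies $\partial_zq=0$. The transformation law of $\sigma$ shows that
$q\,dy^2$ is invariant. So $q=0$ by Lemma~\ref{schwarz}(i). Thus
$1/\sigma=\alpha y+\beta$, where $\alpha$ and $\beta$ are meromorphic and
depend locally only on $z$. The root $y^*=-\beta/\alpha$ is a
$\Ga$-equivariant meromorphic map to $\mathbb P^1$, necessarily non-constant.
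Lemma~\ref{schwarz}(ii), applied to $y^*$ and $z$, proves the claim.

By Weil's local rigidity \cite{We}, $\rho_k$ is then also conjugate to the
inclusion up to sign, for large $k$. The action (\ref{ghys}) of $\rho_k$ thus
preserves a set $\{\pm x_0\}$, and is not proper. This is a contradiction.
\eproof

\n{\it Proof of Theorem B: } The set of parameters of Ghys fibres is closed by
Proposition~\ref{limit}. It suffices to show that each of its accumulation
points, say $0$, is an interior point. By Grauert's direct image theorem, the
triples $(\tau,\rho,f)$, with $f$ a holomorphic $2\times2$ matrix on
$\tilde X_\tau$ satisfying $f(\ga x)=\ga f(x)\rho(\ga)^{-1}$, form a complex
space. Proposition~\ref{limit} gives points of this space with $\tau\ne0$
which converge to a point $(0,\rho_0,f_0)$, where $f_0$ is the developing map
of a complete structure. So the holomorphic function $\tau$ is not locally
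constant there, and it takes every small value in any neighbourhood of this
point.

For nearby triples, $\det f$ is a non-zero constant and $f/\sqrt{\det f}$ is a
local biholomorphism to $G$. The structure it defines is complete by (b).
Hence $X_\tau$ is a Ghys manifold for all small $\tau$.

For the last assertion, Ghys's theorem shows that the set of Ghys fibres has
non-empty interior. Applying the first assertion to discs in coordinate balls
shows that this interior is closed. \eproof

\end{document}
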